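\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Strong openness over local fields]{Strong openness over local fields of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong openness property of plurisubharmonic weights for integration over $\R^n$ and over $\ell$-adic fields, uniformly on compact sets. We also prove the corresponding lower bound for the measure of sublevel sets, and show that the non-integrability locus is subanalytic.
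\end{abstract}

\maketitle

\section{Introduction}

Let $\K$ be $\R$ or a finite extension of $\Q_\ell$, and let $\lambda$ be a Haar measure on $\K^n$. We normalize the absolute value of $\K$ by $d(ax)=|a|\,dx$ and extend it to the completed algebraic closure $\mathbf C$ of $\K$. Let $\Delta\subset\mathbf C^n$ be the open unit polydisc, and let $\varphi\not\equiv-\infty$ be plurisubharmonic on $\Delta$.

For $\K=\R$ this has the usual meaning. For $\ell$-adic $\K$ we use a local form of the definition in \cite{BFJ16}: $\varphi$ is the pointwise limit of a decreasing sequence
\begin{equation}\label{e:psh}
\varphi_k=N_k^{-1}\log\max_{1\le i\le i_k}|f_{k,i}|,\qquad f_{k,i}\in\mathcal O_\K[[z_1,\dots,z_n]],\quad N_k\in\mathbb N.
\end{equation}

The complex theory is well understood. Berndtsson \cite{Be13} proved the openness conjecture of Demailly and Koll\'ar \cite{DK}, after Favre and Jonsson \cite{FJ} had treated dimension two. Guan and Zhou proved Demailly's strong openness conjecture \cite{GZ1} and the sublevel set estimates conjectured in \cite{DK,JM14}; see \cite{GZ2}. The conjecture of Jonsson and Musta\c t\u a \cite{JM12}, that critical valuations are quasi-monomial, was recently proved by Bao, Guan, Mi, Sun, Yuan and Zhou \cite{BG}, after a partial result of Xu \cite{Xu}. Here we ask whether openness needs the domain of integration to be complex at all.

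\emph{\textbf{Strong openness problem over $\K$:} If $F$ is analytic and $|F|^2e^{-\varphi}$ is integrable near a point of $\K^n$, is the same true of $|F|^2e^{-p\varphi}$ for some $p>1$?}

Fix $\alpha\ge0$ and a power series $F\neq0$ with coefficients in $\K$ which converges on $\Delta$. Integrability always refers to $\lambda$. Our answer is the following.

\begin{Theorem}\label{t:main}
For every compact set $T\subset\Delta\cap\K^n$ there is $p>1$ with the following property. If $x\in T$ and $|F|^\alpha e^{-\varphi}$ is integrable near $x$, then $|F|^\alpha e^{-p\varphi}$ is integrable near $x$.
\end{Theorem}

Let $c_x$ be the supremum of all $c\geq 0$ such that $|F|^\alpha e^{-c\varphi}$ is integrable near $x$.

\begin{Theorem}\label{t:vol}
If $0<c_0<\infty$, then for every neighborhood $U$ of $0$ in $\K^n$,
$$\liminf_{\varepsilon\to0}\ \varepsilon^{-1}\lambda\big(\{x\in U: c_0\varphi-\alpha\log|F|<\log\varepsilon\}\big)>0.$$
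\end{Theorem}

The uniformity in Theorem \ref{t:main} gives a substitute for Nadel's coherence theorem.

\begin{Corollary}\label{c:sub}
Near any point of $\Delta\cap\K^n$ there are finitely many $\K$-analytic functions $g_i$ and $\gamma>0$ such that $|F|^\alpha e^{-\varphi}$ and $|F|^\alpha(\max|g_i|)^{-\gamma}$ have the same non-integrability locus. In particular, this locus is subanalytic.
\end{Corollary}

Taking $\mathbb C^n=\R^{2n}$ and the weight $(u,u')\mapsto\varphi(u+\sqrt{-1}\,u')$, we recover strong openness and the sublevel set estimates of \cite{GZ1,GZ2}. By complexifying a parametrization, we also obtain strong openness along every real analytic submanifold of a complex manifold, for example along totally real submanifolds and spheres.

For weights with analytic singularities, the theorems follow from resolution of singularities, as in Igusa's theory \cite{Ig}. For general weights on real submanifolds, the earlier results known to us give integrability of $e^{-c\varphi}$ for small $c$ \cite{Br,Vu,Be22}.

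The complex proofs rest on positivity properties which fail over $\R$. For example, $|x_1^2+x_2^2+x_3^2-x_4|^{-c}$ is integrable near $0$ only for $c<1$, while its restriction to $x_4=0$ is integrable for $c<3/2$. Thus there is no Ohsawa--Takegoshi theorem; compare also \cite{Va}. Moreover, the best real valuation need not compute a complex jumping number of $\varphi$, so \cite{BG} does not apply to it.

We follow the valuative plan of \cite{BFJ08,JM12,JM14}. The new ingredient is Theorem \ref{t:move}. It says that a valuation which is not quasi-monomial can be moved, without enlarging its residue field, so that its log discrepancy drops much faster than its values change. One step of the proof is a count of values, a device which also appears in \cite{BG}.

\begin{Remark}
Real analyticity cannot be weakened to smoothness. Let $\varphi=\frac12\log|z_1|+\log|z_2|$, and consider the smooth totally real surface $\{(x_1,x_2+\sqrt{-1}\exp(-|x_1|^{-1/4}))\}$. On it $e^{-\varphi}$ is integrable near $0$, but no $e^{-p\varphi}$ with $p>1$ is. This is modelled on an example of Greenblatt \cite{Gr}. Our exponent $p$ is not effective, and we do not treat positive characteristic.
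\end{Remark}

\section{Results needed in the proofs}

We fix a nonprincipal ultrafilter on $\mathbb N$. Limits of sequences and the words ``almost all'' refer to it. Constants $C$ may change from line to line.

\subsection{Approximation by analytic singularities}

Let $B(x,r)\subset\mathbf C^n$ be the closed polydisc of radius $r$, and let $\Delta'$ be the open polydisc of radius $1/2$. For $S\subset\Delta$ put
$$M(S)=\sup_S\varphi\quad(\K=\R),\qquad M(S)=\lim_k\sup_S\varphi_k\quad(\K\ \ell\text{-adic}).$$
Then $\varphi\le M(S)$ on $S$. For an analytic map $\pi$ into $\Delta'$, the function $M(\pi(\{|y_j-a_j|\le e^{s_j}\}))$ is convex and increasing in $(s_1,\dots,s_n)$. When $\K=\R$ we replace $\varphi$ by $\frac12(\varphi(z)+\varphi(\bar z))$, which does not change it on $\R^n$.

We use the following consequence of the containment, subadditivity and comparison theorems for perfectoid test ideals; one takes for $\mathfrak c$ the test ideal with exponent $1/N$.

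\begin{Theorem}[\cite{MS}]\label{t:MS}
Let $\mathfrak a\ne0$ be an ideal in a complete regular local ring of mixed characteristic, and let $N\geq1$. There is an ideal $\mathfrak c$ such that $\mathfrak a\subset\mathfrak c^N$ and $\ord_E\mathfrak c\ge N^{-1}\ord_E\mathfrak a-A(\ord_E)$ for every prime divisor $E$ over the ring. Here $A$ is the log discrepancy.
\end{Theorem}

\begin{Proposition}\label{p:approx}
For each $m\ge1$ there are a constant $C_m$ and a nonzero finite tuple $\mathfrak b_m$ of power series over $\K$, convergent on $\Delta$, such that
\begin{align}
mM(S)&\le\sup_S\log|\mathfrak b_m|+C_m &&(S\subset\Delta'),\label{e:D1}\\
\log|\mathfrak b_m(x)|&\le mM(B(x,r))-n\log r+C_m &&(x\in\K^n,\ B(x,r)\subset\Delta').\label{e:D2}
\end{align}
Here $|\mathfrak b_m|$ is the maximum of the absolute values of the entries.
\end{Proposition}

\begin{proof}
For $\K=\R$ this is Demailly's approximation theorem \cite{De}. By the symmetry of $\varphi$, the Bergman space of $e^{-2m\varphi}$ has an orthonormal basis with real coefficients, and finitely many of its elements suffice on $\Delta'$.

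Let $\K$ be $\ell$-adic with uniformizer $\varpi$. Apply Theorem \ref{t:MS} to the ideal $(f_{k,1},\dots,f_{k,i_k})^m$ and to $N_k$, obtaining $\mathfrak c_k$. The ring $\mathcal O_\K[[z]]$ is compact, and convergence in it implies uniform convergence on smaller polydiscs. The limits of sequences $g_k\in\mathfrak c_k$ form an ideal; let $\mathfrak b_m$ generate it.

Since $e^{m\varphi_k}\le|\mathfrak c_k|$, we can choose $g_k\in\mathfrak c_k$ with $\sup_S|g_k|\ge\sup_Se^{m\varphi_k}$. This gives \eqref{e:D1} for $S$ in any smaller polydisc, and hence $\mathfrak b_m\neq0$. The supremum norm on $B(x,|\varpi|^j)$ corresponds to the monomial valuation with weights $(1,j,\dots,j)$ in $(\varpi,z-x)$, whose log discrepancy is $1+nj$. So every $g\in\mathfrak c_k$ satisfies
$$|g(x)|\le|\varpi|^{-1-nj}\sup_{B(x,|\varpi|^j)}e^{m\varphi_k}.$$
In the limit we get \eqref{e:D2}.
\end{proof}

The next lemma is an inequality of Remez type; for $\K=\R$ see \cite{Br}.

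\begin{Lemma}\label{l:remez}
There are $\varepsilon_0,C>0$, depending only on $n$ and $\K$, with the following property. Let $\sigma:B(0,20)\to\Delta'$ be analytic, $M_r=M(\sigma(B(0,r)))>-\infty$, and $c>0$. If $c(M_{20}-M_1)<\varepsilon_0$, then
$$\int_{B(0,1)\cap\K^n}e^{-c\varphi\circ\sigma}d\lambda\le Ce^{-cM_1}.$$
\end{Lemma}

\begin{proof}
It suffices to bound $\int e^{-u}$ when $u\le0$ on $B(0,20)$ and $\sup_{B(0,1)}u>-\varepsilon_0$. Here $u$ is plurisubharmonic if $\K=\R$. In the $\ell$-adic case, by monotone convergence, we may take $u=\gamma\log|f|+\mathrm{const}$ with $f$ analytic and $\gamma>0$.

In one variable, suppose that $u\le0$ on $|s|\le19$ and $\sup_{|s|\le1}u\ge-\varepsilon$. The Riesz decomposition, or Weierstrass preparation, gives
$$u(s)\ge-C\varepsilon+\int\log\frac{|s-\zeta|}{5}\,d\nu(\zeta)\qquad(|s|\le2),$$
where $\nu$ is a measure on $|\zeta|\le3$ of mass at most $C\varepsilon$. The integral of $|s-\zeta|^{-1/2}$ over $\{s\in\K:|s|\le2\}$ is bounded independently of $\zeta\in\mathbf C$. Hence on this set $\int|u|\le C\varepsilon$, and by Jensen's inequality $\int e^{-u}\le C$ for small $\varepsilon$.

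Applying the first estimate to one coordinate at a time, we find $a\in B(0,1)\cap\K^n$ with $u(a)\ge-C\varepsilon_0$. Apply the second estimate on the $\K$-lines through $a$, and integrate in polar coordinates.
\end{proof}

\subsection{Valuations and integration on a resolution}

We recall some facts from \cite[\S\S3--5]{JM12}. Let $X$ be the spectrum of an excellent regular domain containing $\Q$. Valuations are real valued and have a center on $X$. A \emph{resolution} is a projective birational map $\pi:Y\to X$, with $Y$ regular, together with a reduced simple normal crossing divisor $D$ containing the exceptional locus. It \emph{resolves} an ideal if that ideal defines a divisor supported on $D$.

The \emph{retraction} of $v$ is the valuation which is monomial in the components of $D$ and gives them the same values as $v$. It agrees with $v$ on resolved ideals, and its log discrepancy is $v(K_{Y/X}+D)$. The log discrepancy $A(v)=A_X(v)$ is the supremum of these numbers. One calls $v$ \emph{quasi-monomial} if it equals its retraction on some resolution, and then it does so on all higher ones. Moreover:

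\begin{enumerate}
\item[(V1)] $A_X(v)=A_Y(v)+v(K_{Y/X})$.
\item[(V2)] On a local ring, $v(g)\le A(v)\ord(g)$, where $\ord$ is the order at the closed point.
\item[(V3)] Valuations with $A<\infty$ centered at the closed point of a local ring correspond bijectively to those of its completion. This preserves $A$, residue fields and quasi-monomiality.
\item[(V4)] A valuation of rational rank $r$ on a polynomial ring in $r$ variables is quasi-monomial.
\end{enumerate}

Let $R_x$ be the ring of germs of $\K$-analytic functions at $x\in\Delta'\cap\K^n$. For a valuation $v$ on $R_x$ we set
$$v(\varphi)=\sup_m v(\mathfrak b_m)/m.$$
A resolution over $R_x$ spreads out over a neighborhood of $x$. It induces resolutions over nearby rings $R_{x'}$, and a proper map on $\K$-points which is bijective outside null sets. A \emph{chart} is a system of coordinates $y$ at a $\K$-point over $x$ in which $D\subset\{y_1\cdots y_n=0\}$. Finitely many charts cover the $\K$-points over $x$. In a chart, $\pi$ is given by convergent series, and its Jacobian $J$ is a monomial times a unit.

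For small $a\in(\K^\times)^n$ put
$$\delta(a)=|J(a)\,a_1\cdots a_n|,\qquad P(a,\rho)=\{y:|y_j-a_j|\le\rho|a_j|\},\qquad M_a(\rho)=M(\pi(P(a,\rho))).$$
If $\mathfrak b_m$ is resolved, then
\begin{align}
mM_a(1/2)&\le\log|\mathfrak b_m(\pi(a))|+C,\label{e:up}\\
mM_a(\rho)&\ge\log|\mathfrak b_m(\pi(a))|+2n\log(\rho^n\delta(a))-C\qquad(\rho\in|\K^\times|,\ \rho\le1/2).\label{e:low}
\end{align}
The first inequality is \eqref{e:D1}. For the second, rescale $P(a,\rho)$ to the unit polydisc. Then $\pi$ is bounded by $1$, and its Jacobian at the center has absolute value $\rho^n\delta(a)$. By the inverse function theorem, its image contains a polydisc of radius $C^{-1}(\rho^n\delta(a))^2$ about $\pi(a)$, and \eqref{e:D2} applies.

\begin{Lemma}\label{l:growth}
Let $v=\ord_E$, where $E$ is a component of $D$ with a $\K$-point over $x$. Then $v(\mathfrak b_m)\ge m\,v(\varphi)-2nA(v)$ for all $m$.
\end{Lemma}

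\begin{proof}
Fix $l$. The regular $\K$-point gives a $\K$-valued place of the function field of $E$. So $E$ still has a $\K$-point over $x$ on a higher resolution which resolves $\mathfrak b_l$ and $\mathfrak b_m$. Take a chart with $E=\{y_1=0\}$. Combine \eqref{e:up} for $l$ with \eqref{e:low} for $m$, and let $a_1\to0$ with $\rho,a_2,\dots,a_n$ fixed. This gives $v(\mathfrak b_m)+2nA(v)\ge\frac ml v(\mathfrak b_l)$.
\end{proof}

\begin{Proposition}\label{p:suff}
Let $0<c<c'$. There is $m_0=m_0(n,\K,c,c')$ such that for $m\ge m_0$ and $x\in\Delta'\cap\K^n$, if $|F|^\alpha|\mathfrak b_m|^{-c'/m}$ is integrable near $x$, then so is $|F|^\alpha e^{-c\varphi}$.
\end{Proposition}

\begin{proof}
Work in a chart of a resolution of $F$ and $\mathfrak b_m$, and write $\delta=\delta(a)$. By \eqref{e:up}, \eqref{e:low} and convexity in $\log\rho$, for small $a$ we have
$$M_a(20\delta)-M_a(\delta)\le\frac{\log20}{|\log2\delta|}\big(M_a(1/2)-M_a(\delta)\big)\le\frac{7n(n+1)}m.$$
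For large $m$, Lemma \ref{l:remez} and \eqref{e:low} show that the mean of $e^{-c\varphi\circ\pi}$ over $P(a,\delta)\cap\K^n$ is at most
$$C\,|\mathfrak b_m(\pi(a))|^{-c/m}\,\delta(a)^{-2n(n+1)c/m}.$$
Each monomial varies by a bounded factor on $P(a,\delta)$. Also $y\in P(a,\delta(a))$ whenever $a\in P(y,C^{-1}\delta(y))$. By Fubini's theorem, it therefore suffices to integrate the last expression against $|F\circ\pi|^\alpha|J|\,d\lambda(a)$.

Let $A_j$, $f_j$, $\beta_j$ be the exponents of $|a_j|$ in $\delta$, $|F\circ\pi|$, $|\mathfrak b_m\circ\pi|$. By hypothesis, $c'\beta_j/m<A_j+\alpha f_j$. Hence
$$A_j+\alpha f_j-\frac{c\beta_j}m-\frac{2n(n+1)cA_j}{m}\ge\Big(1-\frac c{c'}-\frac{2n(n+1)c}m\Big)A_j>0$$
for large $m$, and the integral converges.
\end{proof}

\begin{Proposition}\label{p:nec}
Take a chart of a resolution of $F$ over $R_0$. Let $v$ be monomial in it, with weights $\gamma_1,\dots,\gamma_r>0$ on $y_1,\dots,y_r$, where $r\geq1$. Suppose that $c\,v(\varphi)\ge A(v)+\alpha v(F)$. Then for every $\K$-point $y'$ of $\{y_1=\dots=y_r=0\}$ close enough to $0$, and every neighborhood $U$ of $\pi(y')$,
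$$\liminf_{\varepsilon\to0}\varepsilon^{-1}\lambda\big(U\cap\{c\varphi-\alpha\log|F|<\log\varepsilon\}\big)>0.$$
In particular, $|F|^\alpha e^{-c\varphi}$ is not integrable near $\pi(y')$.
\end{Proposition}

\begin{proof}
Put $\gamma_j=0$ for $j>r$, and $h_\rho(s)=M(\pi(\{|y_j|\le\rho e^{-s\gamma_j}\}))$. This is finite by \eqref{e:D2}. For each $m$, \eqref{e:D1} gives $h_\rho(s)\le-s\,v(\mathfrak b_m)/m+C$ for some $\rho>0$. The asymptotic slope of a finite convex function on an open orthant, in a given direction, does not depend on the base point. So for one fixed $\rho$ we have $h_\rho(s)\le h_\rho(0)-s\,v(\varphi)$ for all $s\geq0$.

Let $|y'|<\rho$. Consider the $\K$-points with $C^{-1}\rho e^{-s\gamma_j}\le|y_j|\le\rho e^{-s\gamma_j}$ for $j\le r$, whose other coordinates lie in a fixed compact set of positive measure, near those of $y'$ and away from the coordinate hyperplanes. For large $s$ their image lies in $U$ and has measure at least $C^{-1}e^{-sA(v)}$. On it, $c\varphi-\alpha\log|F|\le-sA(v)+C$. This proves the estimate. Integrating it against $\varepsilon^{-2}d\varepsilon$ gives the last assertion.
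\end{proof}

\subsection{The log discrepancy as a sum of depths}

Let $k$ be a field of characteristic zero, and let $v$ be a valuation on $k[x_1,\dots,x_r]$ centered at the origin. Put $K_j=k(x_1,\dots,x_j)$, and extend $v$ to the algebraic closure $\overline{K_r}$. The $j$-th \emph{depth} of $v$ is
$$t_j=\sup\{v(x_j-\beta):\beta\in\overline{K_{j-1}}\}.$$
Depths do not change under algebraic extension of $k$. For $\tau<t_j$ and $0\ne Q\in K_{j-1}[x_j]$, let $n_Q(\tau)$ be the number of roots of $Q$ with $v(x_j-\beta)\ge\tau$. Roots are always counted with multiplicity. The Newton polygon of $Q(x_j+Z)$ shows that
\begin{equation}\label{e:der}
v(\partial_j^NQ)+N\tau\le v(Q)\qquad\text{for }N=n_Q(\tau).
\end{equation}

The following formula belongs to the theory of K\"ahler seminorms \cite{Te}. We include a proof.

\begin{Lemma}\label{l:depth}
$A(v)=t_1+\dots+t_r$.
\end{Lemma}

\begin{proof}
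We have
\begin{equation}\label{e:jac}
A(v)=\sup_{g_1,\dots,g_r\in K_r^\times}\Big(\sum v(g_l)-v(\det(\partial_jg_l))\Big).
\end{equation}
Indeed, on a resolution of the $g_l$ the form $\bigwedge dg_l/g_l$ is a section of $K_Y+D$. On any resolution it generates $K_Y+D$ at the center of $v$ for suitable $g_l$.

Given $\tau_j<t_j$, choose $Q$ with $n_Q(\tau_j)\geq1$. By \eqref{e:der}, some derivative $g_j$ of $Q$ satisfies $v(g_j)-v(\partial_jg_j)\ge\tau_j$. The Jacobian matrix of these $g_j$ is triangular, so $A(v)\ge\sum t_j$.

For the converse, let $O$ be the valuation ring of $\overline{K_r}$. For a subfield $E\supset k$, let $\Omega(E)$ be the $O$-module generated by the forms $dg/g$, $g\in E^\times$. We claim that $dh/h\in\Omega(E)$ for every $h\neq0$ algebraic over $E$, and use induction on the degree of $h$. Let $P$ be its minimal polynomial, of degree at least $2$. Among $0$ and the roots of $P'$, let $\beta$ be closest to $h$. Put $u=h-\beta$ and write $0=P(h)=\sum e_lu^l$ with $e_l\in E(\beta)$. The choice of $\beta$ gives $v(uP'(h))=\min_{l\ge1}v(e_lu^l)\le v(e_0)$. Since
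$$uP'(h)\,\frac{du}u=-\sum_{e_l\neq0} e_lu^l\,\frac{de_l}{e_l},$$
induction gives $du/u\in\Omega(E)$. As $v(u),v(\beta)\ge v(h)$, the claim follows.

Now take finitely many elements of $K_j^\times$ and factor them over $\overline{K_{j-1}}$. Among their zeros and poles $\beta$, let $a$ be closest to $x_j$. Writing $x_j-\beta=(x_j-a)+(a-\beta)$, we see that their logarithmic differentials lie in $\Omega(K_{j-1})+O\,d(x_j-a)/(x_j-a)$. By induction on $j$, a wedge product of $j$ elements of $\Omega(K_j)$ equals $g\,dx_1\wedge\dots\wedge dx_j$ with $v(g)\ge-t_1-\dots-t_j$. Now use \eqref{e:jac}.
\end{proof}

\subsection{Moving a valuation without enlarging its residue field}

\begin{Theorem}\label{t:move}
Let $\kappa$ be a field of characteristic zero, and let $v$ be a valuation on $\kappa[x_1,\dots,x_r]$ centered at the origin. Assume that $A(v)<\infty$, that the residue field $k$ of $v$ is algebraic over $\kappa$, and that the rational rank of $v$ is less than $r$. Then for every $N$ there are $d\in(0,1/N)$ and a valuation $w$ centered at the origin, whose residue field embeds in $k$ over $\kappa$, such that
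$$|w(g)-v(g)|\le d\deg g\quad\text{for all polynomials }g\ne0,\qquad A(w)\le A(v)-Nd.$$
\end{Theorem}

The henselization of $\kappa(x_1,\dots,x_r)$ contains a copy of $k$. By Lemma \ref{l:depth} we may therefore assume $\kappa=k$. Let $\Gamma_j=v(K_j^\times)$. The depths are finite, so factoring in one variable at a time gives $0\le v(g)\le C\deg g$ for polynomials $g\neq0$.

Let $E=k(h_1,\dots,h_s)$ be a subfield of $\overline{K_r}$, and let $d_i>0$ tend to $0$. We say that valuations $w_i$ on $E$, trivial on $k$, \emph{converge to $v$ at rate $d_i$} if there is $C$ such that, for almost all $i$,
$$|w_i(g)-v(g)|\le Cd_im$$
for all $m$ and all nonzero $g$ which are polynomials of degree at most $m$ in $h_1,\dots,h_s$. This does not depend on the generators.

\begin{Lemma}\label{l:finite}
Let $E/K_j$ be finite, $j\geq1$, and let $w_i$ converge to $v$ on $K_j$ at rate $d_i$. Then the $w_i$ have extensions to $E$ which converge to $v$ at rate $d_i$. Any extensions which converge pointwise to $v$ do so at this rate.
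\end{Lemma}

\begin{proof}
Let $g\in E^\times$ have degree at most $m$ in fixed generators. The coefficients of its characteristic polynomial over $K_j$ are quotients of polynomials of degree $O(m)$. List in increasing order the values of $g$ under all extensions of $v|_{K_j}$, repeated according to local degrees, and do the same for $w_i$. By Newton polygons, both lists are bounded by $C_0m$ in absolute value, and they differ termwise by $O(d_im)$.

By the approximation theorem, choose $e\in E$ with $v(e)=0$ and with value greater than $2$ under the other extensions. Let $n_1$ be the local degree of $v$. For almost all $i$, extensions of $w_i$ of total local degree $n_1$ give $e$ the value $O(d_i)$, and the others give it a value greater than $1$. Call the former \emph{near}.

Fix an integer $L>4C_0$. The $n_1$ smallest entries in the list for $ge^{Lm}$ and $w_i$ come from the near extensions. The corresponding entries for $v$ all equal $v(g)$. So near extensions converge at rate $d_i$. Pointwise convergent extensions are near for almost all $i$.
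\end{proof}

Define the $j$-th \emph{density} of $v$ by
$$\mu_j(\tau)=\sup_{Q\in k[x_1,\dots,x_j]\setminus k}\frac{n_Q(\tau)}{\deg Q}\in(0,1],\qquad\mu_j=\lim_{\tau\uparrow t_j}\mu_j(\tau).$$
If the supremum defining $t_j$ is attained, then $\mu_j>0$.

For a valuation $u$ on an algebraically closed field, let $u[\beta,\tau]$ be the Gauss valuation
$$\sum g_l(y-\beta)^l\longmapsto\min_l\,(u(g_l)+l\tau).$$
It depends only on the disc $D_u(\beta,\tau)=\{\zeta:u(\zeta-\beta)\ge\tau\}$ and on $\tau$. The function $\tau\mapsto u[\beta,\tau](G)$ is concave, and its left derivative is the number of roots of $G$ in that disc.

\begin{Lemma}\label{l:lift}
Suppose that $\mu_j>0$. There is an element $a$ of the henselization $K_j^h$, algebraic over $K_{j-1}$, such that the following holds for $E=K_{j-1}(a)$.
\begin{enumerate}
\item If $t_j$ is attained, then $t_j\notin\Gamma_{j-1}\otimes\Q$ and $v=v[a,t_j]$ on $E(x_j)$. Otherwise $E(x_j)/E$ is immediate.
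\item Let $w_i$ converge to $v$ on $E$ at rate $d_i$. There are $a_i$ in the henselization of $(E,w_i)$ such that $w_i[a_i,\tau_i]$ converges to $v$ on $E(x_j)$ at rate $d_i$ whenever $\tau_i=t_j+O(d_i)$. If $t_j$ is attained, we can take $a_i=a$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $y=x_j$, $t=t_j$, $\mu=\mu_j$. In residue characteristic zero, a disc contains the average of any finite set of its points. So averaging conjugates over $K_j^h$ turns any $\beta\in\overline{K_{j-1}}$ into an $a\in\overline{K_{j-1}}\cap K_j^h$ with $v(y-a)\ge v(y-\beta)$.

If $t$ is attained, take $v(y-a)=t$. Were $t\in\Gamma_{j-1}\otimes\Q$, the approximation could be improved, because the residue field of $\overline{K_j}$ is $\bar k$. Both assertions follow in this case.

Suppose that $t$ is not attained. Fix $\tau_0<\tau_1<t$ with $\mu_j(\tau_0)<1.1\mu$, and fix $a$ with $v(y-a)>\tau_1$. For $\tau_1<\tau<t$, choose $Q$ with $n_Q(\tau)\ge0.9\mu\deg Q$. All conjugates over $E^h$ of the disc $\{\beta:v(y-\beta)\ge\tau\}$ lie in $D_v(a,\tau_1)$ and contain equally many roots of $Q$. Since $n_Q(\tau_1)<1.1\mu\deg Q$, the disc is Galois invariant, and so it contains some $a_\tau\in E^h$. For $0\neq G\in E[y]$ and $\tau$ near $t$, the disc contains no root of $G$, so $v(G(y)/G(a_\tau)-1)>0$. This proves (1).

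To prove (2), write $w=w_i$ and $d=d_i$, and extend $w$ to $\overline E$. Degrees refer to the generators $x_1,\dots,x_{j-1},a,y$. Choose $Q\in k[x_1,\dots,x_j]$ of degree $m$ with
$$N:=n_Q(t-d)\ge0.9\mu m.$$
No constant below depends on $i$ or $Q$. We will show that over $w$ most of these $N$ roots still lie in a single small disc.

For $u\in\{v,w\}$ and a root $\beta$ of $Q$, put $u_\beta=u[\beta,t]$. We allow polynomials to contain auxiliary variables $Z_l$. These have degree zero and prescribed real weights, and all valuations are extended to them monomially.

\emph{A transfer principle.} Let $G_1,G_2$ be nonzero polynomials of degree at most $e$. Then the sum of the $N$ largest numbers $u_\beta(G_1/G_2)$ changes by at most $Cdme$ when $v$ is replaced by $w$. Indeed, give $Z_0$ the weight $t$. These numbers are the valuations of the roots of
$$\operatorname{Res}_y\big(Q(y),\ T\,G_2(y+Z_0)-G_1(y+Z_0)\big),$$
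a polynomial in $T$ whose coefficients have degree at most $2me$. The sum in question is a difference of two ordinates of its Newton polygon.

\emph{A function which detects the cluster.} Put $\rho(\beta)=t-v(y-\beta)>0$. If $\deg G\le e$, both $v(G)$ and $v_\beta(G)$ exceed $v[\beta,t-\rho(\beta)](G)$ by an amount between $0$ and $e\rho(\beta)$. Hence
\begin{equation}\label{e:osc}
|v_\beta(G)-v(G)|\le e\rho(\beta).
\end{equation}
Fix an integer $L\ge2(t-\tau_0)/(\tau_1-\tau_0)$, give $Z_1$ the weight $\tau_1$, and put $G_0=Q\cdot(y-a+Z_1)^{Lm}$. We claim that for every root $\beta$,
\begin{equation}\label{e:peak}
v_\beta(G_0)\le v(G_0)-\tfrac12\mu m\rho(\beta)+Cmd.
\end{equation}
The second factor of $G_0$ contributes at most $0$ to $v_\beta(G_0)-v(G_0)$. If $\rho(\beta)\le d$, use \eqref{e:osc}. If $d<\rho(\beta)\le t-\tau_0$, write
$$v_\beta(Q)-v(Q)=\sum_{\beta'}\big(\min\{t,v(\beta-\beta')\}-v(y-\beta')\big).$$
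The $N$ roots with $\rho(\beta')\le d$ contribute at most $d-\rho(\beta)$ each. Only roots with $\rho(\beta')=\rho(\beta)$ contribute positively. There are at most $0.2\mu m$ of them, and each contributes at most $\rho(\beta)$. Finally, if $\rho(\beta)>t-\tau_0$, the second factor contributes at most $-2m\rho(\beta)$ and $Q$ at most $m\rho(\beta)$. This proves \eqref{e:peak}.

\emph{Averages over $w$.} By \eqref{e:osc} for the $N$ closest roots and by the transfer principle, there is a collection $\Sigma$ of $N$ roots with
\begin{equation}\label{e:sigma}
\sum_{\beta\in\Sigma}w_\beta(G_0)\ge Nv(G_0)-Cm^2d.
\end{equation}
Let $G\neq0$ have degree at most $e\geq1$, and fix an integer $q\ge2/\mu$. Put $G_\pm=G_0^{qe}G^{\pm m}$. By \eqref{e:osc} and \eqref{e:peak}, $v_\beta(G_\pm)\le v(G_\pm)+Cemd$ for all $\beta$. The transfer principle gives
$$\sum_{\beta\in\Sigma}w_\beta(G_\pm)\le Nv(G_\pm)+Cem^2d.$$
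Subtract $qe$ times \eqref{e:sigma} and divide by $mN$. We find that the mean of $w_\beta(G)-v(G)$ over $\Sigma$ has absolute value at most $Ced$. The same holds for $\min\{w_\beta(G)-v(G),0\}$, as one sees by using $G+Z_2$ with $Z_2$ of weight $v(G)$. So the mean of $|w_\beta(G)-v(G)|$ is at most $Ced$. Consequently, for a fixed $C_1$, at least four fifths of the $\beta\in\Sigma$ satisfy
$$|w_\beta(G)-v(G)|\le C_1ed.$$
We call these roots \emph{good for $G$}.

\emph{The disc.} Let $\beta$ be good for $Q$, $\partial_y^NQ$ and $y-a$. By \eqref{e:der},
$$w_\beta(\partial_y^NQ)+Nt\le w_\beta(Q)+C_2md.$$
Put $\sigma=t-C_3d$ with $C_3=10C_2/\mu$, and let $N'$ be the number of roots of $Q$ in $D_w(\beta,\sigma)$. Then
$$w_\beta(Q)-N'C_3d\le w[\beta,\sigma](Q)\le w_\beta(\partial_y^NQ)+N\sigma\le w_\beta(Q)+C_2md-NC_3d.$$
Thus $N'\ge0.8\mu m$. For small $d$, this disc lies in $D_w(a,\tau_1)$, because $\beta$ is good for $y-a$. The number of roots in $D_w(a,\tau_1)$ is at most
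$$\frac{w[a,\tau_1](Q)-w[a,\tau_0](Q)}{\tau_1-\tau_0}\le n_Q(\tau_0)+Cmd\le1.2\mu m.$$
So $D_w(\beta,\sigma)$ is the only disc with parameter $\sigma$ in $D_w(a,\tau_1)$ which contains at least $0.8\mu m$ roots. It is therefore independent of $\beta$ and Galois invariant, and it contains a point $a_i$ of the henselization of $(E,w)$.

For any $G$, some $\beta\in\Sigma$ is good for $G$ and for the three polynomials above. Since $w[a_i,\sigma]=w[\beta,\sigma]$, we obtain $|w[a_i,\tau_i](G)-v(G)|\le Ced$.
\end{proof}

\begin{Lemma}\label{l:count}
If all $\mu_j$ are positive, then $v$ has rational rank $r$.
\end{Lemma}

\begin{proof}
By Lemma \ref{l:lift}(1), $\Gamma_r$ is finitely generated, and its rank $e$ is the number of attained depths. Let $t_j$ be attained. On $K_j$ the valuations $w_i=v[a,t_j-1/i]$ converge to $v$ at rate $1/i$. By Lemmas \ref{l:finite} and \ref{l:lift}, they extend to $K_r$ with the same rate. Put
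$$\chi_j(g)=\lim_i\ i\,(w_i(g)-v(g)),\qquad g\in K_r^\times.$$
If $v(g)=0$, then $v(g-g_0)>0$ for some $g_0\in k^\times$, so $w_i(g)=0$ for almost all $i$. Hence $\chi_j$ is a homomorphism $\Gamma_r\to\R$. It vanishes on $\Gamma_{j-1}$ but not on $\Gamma_j$, so the $\chi_j$ form a basis of $\operatorname{Hom}(\Gamma_r,\R)$.

Since $|\chi_j(g)|\le C\deg g$, polynomials of degree at most $m$ take only $O(m^e)$ values. As the residue field is $k$, they take exactly $\binom{m+r}r$ values. Therefore $e=r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:move}]
To control residue fields, we realize all valuations inside one field. Adjoin variables $z_{j,l}$ ($1\le j\le r$, $l\in\mathbb N$) to $K_r$. Give them values which are linearly independent over $\Q$ modulo $\Gamma_r\otimes\Q$, and dense in $\R$ for each $j$. Let $(H,v)$ be the henselization of the resulting field. Its residue field is $k$. Let $H_j$ be the algebraic closure in $H$ of $K_j(z_{j',l}:j'\le j)$.

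For a subfield $E\subset H$, call a sequence of $k$-embeddings $\iota_i:E\to H$ \emph{faithful} if each $g\in E^\times$ satisfies $v(\iota_i(g)/g-1)>0$ for almost all $i$. Then $v\circ\iota_i$ converges pointwise to $v$.

A faithful sequence on $K_j$ extends faithfully to any finite extension $E\subset H$. To see this, regard it as a valued embedding $\iota$ into the ultrapower of $H$, which is henselian. It extends to $K_j^h$. The extension $E^h/K_j^h$ is totally and tamely ramified. So it is a tower of radical extensions $\theta^q=b$, each of ramification index $q$. At each stage send $\theta$ to $\theta\,(\iota(b)/b)^{1/q}$, using the root congruent to $1$. Faithfulness persists, since every nonzero sum $\sum_{l<q}g_l\theta^l$ has a unique term of least value. The image of a primitive element of $E$ now defines $\iota_i$ on $E$ for almost all $i$.

By Lemma \ref{l:count}, some density vanishes. Let $s$ be the largest index with $\mu_s=0$; then $t_s$ is not attained. Choose elements $z_i$ among the $z_{s,l}$ with $v(z_i)=t_s-\varepsilon_i$ and $\varepsilon_i\downarrow0$. Define $\iota_i:K_s\to H_s$ by fixing $K_{s-1}$ and sending $x_s$ to $x_s+z_i$. Factoring polynomials in $x_s$ shows that this sequence is faithful, and that
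$$0\le v(g)-v(\iota_i(g))\le d_i\deg g,\qquad d_i:=\mu_s(t_s-\varepsilon_i)\,\varepsilon_i=o(\varepsilon_i).$$
The $s$-th depth of $v\circ\iota_i$ is $t_s-\varepsilon_i$.

Let $j>s$. Suppose that we have a faithful sequence $\iota_i:K_{j-1}\to H_{j-1}$ such that $w_i=v\circ\iota_i$ converges to $v$ at rate $d_i$. Take $a$ and $E$ from Lemma \ref{l:lift}, and extend $\iota_i$ faithfully to $E$. By Lemma \ref{l:finite} the rate is preserved.

If $t_j$ is attained, put $\iota_i(x_j)=\iota_i(a)+(x_j-a)$. Since $t_j\notin v(H_{j-1}^\times)\otimes\Q$, this realizes $w_i[a,t_j]$. It is faithful, because each polynomial in $x_j-a$ has a unique term of least value.

If $t_j$ is not attained, extend $\iota_i$ to the henselization of $(E,w_i)$, and put $\iota_i(x_j)=\iota_i(a_i)+z_{j,l}$, where $\tau_i=v(z_{j,l})\in(t_j-d_i,t_j)$. This realizes $w_i[a_i,\tau_i]$. For $g\in E(x_j)^\times$ there is $g_0\in E$ with $v(g/g_0-1)>0$, and then $w_i(g/g_0-1)>0$ for almost all $i$. So the sequence is again faithful.

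In both cases the image lies in $H_j$, the rate is $d_i$ by Lemma \ref{l:lift}(2), and the $j$-th depth is at most $t_j$. At $j=r$ we obtain valuations $w_i$ with residue field $k$ which converge to $v$ at rate $d_i$. For almost all $i$ they are centered at the origin, and $A(w_i)\le A(v)-\varepsilon_i$ by Lemma \ref{l:depth}. Since $d_i=o(\varepsilon_i)$, the theorem follows.
\end{proof}

\section{Proofs of Theorems \ref{t:main} and \ref{t:vol}}

Both theorems will come from the next statement, in which the constant sequence $x_i=0$ is allowed.

\begin{Proposition}\label{p:key}
Let $x_i\to0$ in $\K^n$, and suppose that $c_{x_i}\to c\in(0,\infty)$. Then for almost all $i$ and every neighborhood $U$ of $x_i$,
$$\liminf_{\varepsilon\to0}\varepsilon^{-1}\lambda\big(U\cap\{c\varphi-\alpha\log|F|<\log\varepsilon\}\big)>0.$$
\end{Proposition}

\subsection{Step 1: Admissible valuations}

Let $R=R_0$, let $\K^*$ be the ultrapower of $\K$, and let $\mathrm{ev}:R\to\K^*$ be the map $g\mapsto(g(x_i))_i$. Call a valuation $v$ on $R$ \emph{admissible} if its residue field has a place with values in $\K^*$ which is finite on $R$ and induces $\mathrm{ev}$.

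Let $v$ be admissible and let $Y$ be a resolution. By the valuative criterion of properness, the closure of the center of $v$ on $Y$ has a $\K^*$-point over $\mathrm{ev}$. This closure is defined by finitely many homogeneous equations. So for almost all $i$ it has a $\K$-point $y^{(i)}$ over $x_i$. By compactness, the $y^{(i)}$ converge to a $\K$-point over $0$. Thus almost all of them lie in one chart, in which the retraction of $v$ is monomial, and Proposition \ref{p:nec} can be applied with $y'=y^{(i)}$.

It follows that every admissible $w$ satisfies
\begin{equation}\label{e:ineq}
c\,w(\varphi)\le A(w)+\alpha w(F).
\end{equation}
Otherwise $c'w(\mathfrak b_m)/m>A(w)+\alpha w(F)$ for some $m$ and some $c'<c$. The same inequality holds for the retraction of $w$ on a resolution of $F$ and $\mathfrak b_m$. Proposition \ref{p:nec} then gives $c_{x_i}\le c'$ for almost all $i$, a contradiction.

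\subsection{Step 2: An extremal valuation}

Put $c_i'=c_{x_i}+1/i$. By Proposition \ref{p:suff}, $|F|^\alpha|\mathfrak b_l|^{-c_i'/l}$ is not integrable near $x_i$ when $l$ is large, depending on $i$. So on a resolution over $R_{x_i}$ there is a divisor $E_i$, with a $\K$-point over $x_i$, such that a multiple $v_i$ of $\ord_{E_i}$ satisfies
$$A(v_i)+\alpha v_i(F)=1,\qquad v_i(\varphi)\ge1/c_i'.$$
By (V2), for $0\ne g\in R$ we have $v_i(g)\le\ord_{x_i}(g)\le\ord_0(g)$ for almost all $i$. Hence $v(g)=\lim_iv_i(g)$ defines a valuation on $R$. By Lemma \ref{l:growth},
\begin{equation}\label{e:bm}
v(\mathfrak b_m)\ge m/c-2n\qquad\text{for all }m.
\end{equation}
In particular $v$ is nontrivial and $c\,v(\varphi)\geq1$.

For a resolution $(Y,D)$ over $R$, we have $A(v_i)\ge v_i(K_{Y/X}+D)$ for almost all $i$. The right side tends to $v(K_{Y/X}+D)$, because any divisor on $Y$ is the difference of the divisors of two ideals of $R$. Therefore
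\begin{equation}\label{e:norm}
A(v)+\alpha v(F)\le1.
\end{equation}

The valuation $v$ is admissible. Indeed, the regular $\K$-point of $E_i$ gives a valuation ring $W_i\subset\mathcal O_{v_i}$ which dominates $R_{x_i}$ and has residue field $\K$. The elements of $\operatorname{Frac}R$ which lie in $W_i$ for almost all $i$ form a valuation ring contained in $\mathcal O_v$. Its residue map to $\K^*$ extends $\mathrm{ev}$.

\subsection{Step 3: The extremal valuation is quasi-monomial}

By Abhyankar's inequality, we can choose a resolution $Y$ of $F$ such that the residue field $k$ of $v$ is algebraic over the residue field $\kappa$ of its center $\xi\in Y$. Write $\widehat{\mathcal O}_{Y,\xi}=\kappa[[y_1,\dots,y_r]]$, so that $F$ and the equation of $K_{Y/X}$ are monomials times units. By (V3) we may regard $v$ as a valuation on $\kappa[y_1,\dots,y_r]$ with log discrepancy $A_Y(v)<\infty$.

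Suppose that $v$ is not quasi-monomial. By (V4), Theorem \ref{t:move} applies. For large $N$ it gives $d$ and $w$, and by (V3) we may regard $w$ as a valuation centered at $\xi$. Its residue field lies between $\kappa$ and $k$. Restricting the place of $k$ shows that $w$ is admissible. By (V1) and \eqref{e:norm},
$$A(w)+\alpha w(F)\le1-Nd+Cd,$$
where $C$ is independent of $N$.

Fix an integer $L$ with $L\min_jv(y_j)>2/c$. Let $g$ be an entry of $\mathfrak b_m$, and write $g=g_0+g_1$, where $g_0\in\kappa[y]$ has degree less than $Lm$ and $g_1$ has order at least $Lm$. For large $N$, both $v(g_1)$ and $w(g_1)$ are at least $m/c$. By \eqref{e:bm}, $v(g_0)\ge m/c-2n$. Hence $w(g)\ge m/c-2n-dLm$. Letting $m\to\infty$, we get
$$c\,w(\varphi)\ge1-cLd.$$
For $N>C+cL$ this contradicts \eqref{e:ineq}.

Thus $v$ is quasi-monomial and admissible, and $c\,v(\varphi)\ge A(v)+\alpha v(F)$. Choose a resolution of $F$ on which $v$ equals its retraction. Proposition \ref{p:nec}, applied at the points $y^{(i)}$ of Step 1, proves Proposition \ref{p:key}. \qed

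\subsection{Step 4: Conclusion}

Theorem \ref{t:vol} is the case $x_i=0$ of Proposition \ref{p:key}.

Suppose that Theorem \ref{t:main} fails. Then there are $x_i\in T$ near which $|F|^\alpha e^{-\varphi}$ is integrable but $|F|^\alpha e^{-(1+1/i)\varphi}$ is not. In particular $c_{x_i}\to1$. After a translation, and a rescaling if $\K=\R$, we may assume that $x_i\to0$. By Proposition \ref{p:key}, $|F|^\alpha e^{-\varphi}$ is not integrable near $x_i$ for almost all $i$. This contradiction proves Theorem \ref{t:main}.

For Corollary \ref{c:sub} we again work near $0$. Take $p$ from Theorem \ref{t:main} for a compact neighborhood of $0$, and take $m\ge m_0(n,\K,1,p)$. If $|F|^\alpha e^{-\varphi}$ is integrable near $x$, then so is $|F|^\alpha e^{-p\varphi}$, and by \eqref{e:D1} so is $|F|^\alpha|\mathfrak b_m|^{-p/m}$. The converse is Proposition \ref{p:suff}. Finally, take a resolution of $F$ and $\mathfrak b_m$. The non-integrability locus of $|F|^\alpha|\mathfrak b_m|^{-p/m}$ is the image under $\pi$ of the $\K$-points of those components $E$ of $D$ with
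$$\frac pm\ord_E\mathfrak b_m\ge A(\ord_E)+\alpha\ord_EF.$$
It is therefore subanalytic. \qed

\begin{thebibliography}{99}

\bibitem{BG} S. Bao, Q. Guan, Z. Mi, X. Sun, Z. Yuan and X. Zhou, \emph{Zhou valuations, asymptotic jumping numbers and quasi-monomiality}, arXiv:2612.49227.

\bibitem{Be13} B. Berndtsson, \emph{The openness conjecture for plurisubharmonic functions}, arXiv:1305.5781.

\bibitem{Be22} B. Berndtsson, \emph{Plurisubharmonic functions and real submanifolds of $\mathbb C^n$}, arXiv:2210.00530.

\bibitem{BFJ08} S. Boucksom, C. Favre and M. Jonsson, \emph{Valuations and plurisubharmonic singularities}, Publ. Res. Inst. Math. Sci. 44 (2008).

\bibitem{BFJ16} S. Boucksom, C. Favre and M. Jonsson, \emph{Singular semipositive metrics in non-Archimedean geometry}, J. Algebraic Geom. 25 (2016).

\bibitem{Br} A. Brudnyi, \emph{Local inequalities for plurisubharmonic functions}, Ann. of Math. 149 (1999).

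\bibitem{De} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001).

\bibitem{FJ} C. Favre and M. Jonsson, \emph{Valuations and multiplier ideals}, J. Amer. Math. Soc. 18 (2005).

\bibitem{Gr} M. Greenblatt, \emph{Newton polygons and local integrability of negative powers of smooth functions in the plane}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{GZ1} Q. Guan and X. Zhou, \emph{A proof of Demailly's strong openness conjecture}, Ann. of Math. 182 (2015); see also arXiv:1311.3781.

\bibitem{GZ2} Q. Guan and X. Zhou, \emph{Effectiveness of Demailly's strong openness conjecture and related problems}, Invent. Math. 202 (2015).

\bibitem{Ig} J. Igusa, \emph{An introduction to the theory of local zeta functions}, AMS/IP, 2000.

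\bibitem{JM12} M. Jonsson and M. Musta\c t\u a, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).

\bibitem{JM14} M. Jonsson and M. Musta\c t\u a, \emph{An algebraic approach to the openness conjecture of Demailly and Koll\'ar}, J. Inst. Math. Jussieu 13 (2014).

\bibitem{MS} L. Ma and K. Schwede, \emph{Perfectoid multiplier/test ideals in regular rings and bounds on symbolic powers}, Invent. Math. 214 (2018).

\bibitem{Te} M. Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Simons Symposia, Springer, 2016.

\bibitem{Va} A. N. Varchenko, \emph{Newton polyhedra and estimation of oscillating integrals}, Funct. Anal. Appl. 10 (1976).

\bibitem{Vu} D.-V. Vu, \emph{Complex Monge--Amp\`ere equation for measures supported on real submanifolds}, Math. Ann. 372 (2018).

\bibitem{Xu} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).

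\end{thebibliography}

\end{document}
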